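\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Cauchy and stable laws for random divisor sums]{Cauchy and stable limit laws for divisor sums twisted by a random multiplicative function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of $\sum_{k\le x}d_\alpha(k)f(k)$, where $f$ is a Steinhaus random multiplicative function, for every $\alpha>1$. For $\alpha\ge2$, which covers all the classical divisor functions, the limit is a complex Cauchy law with a deterministic scale. For $1<\alpha<2$ it is a stable law of index $2/\alpha$ whose scale is given by critical multiplicative chaos. The proof rests on a Gaussian approximation of the random Euler product over long intervals.
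\end{abstract}

\maketitle

\section{Introduction}

In this note we find the limiting distribution of
\[
S_\alpha(x)=\sum_{k\le x}d_\alpha(k)f(k)
\]
for every real $\alpha>1$. Here $f$ is a Steinhaus random multiplicative function and $d_\alpha(k)$ is the $k$th Dirichlet coefficient of $\zeta(s)^\alpha$. Thus $d_2(k)$ is the number of divisors of $k$.

The range $0<\alpha\le1$ is understood. Harper \cite{Ha} showed that $S_1(x)$ typically has size $\sqrt x(\log\log x)^{-1/4}$, and asked for its limit law. Gorodetsky and Wong found the limit first for $\alpha<1$ \cite{GW1,GW2} and then for $\alpha=1$ \cite{GW3}. It is Gaussian, with a random variance given by a subcritical or critical multiplicative chaos. See \cite{HKK} for a unified construction of these measures, and \cite{NPS,NPSV,AN} for parallel results on holomorphic chaos.

In the supercritical range $\alpha>1$ the available results are bounds for moments. Gerspach \cite{Ge} determined the low moments of the related sums $\sum_{k\le x}d_\alpha(k)f(k)k^{-1/2}$ up to powers of $\log\log x$, and found a change of exponent at $\alpha=2$. For $1<\alpha<2$, Hamdan \cite{Ham} recently proved the upper bounds for the low moments of $S_\alpha(x)$ that supercritical chaos predicts. As far as we know, no limit law has been proved for any $\alpha>1$, and even the exact typical order of $S_2(x)$ has not been known.

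Our starting point is an idea of Saksman and Webb \cite{SW1,SW2}. They cut the primes into blocks, freeze $p^{-it}$ in each block, and couple each block sum with a Gaussian variable. We apply this to the large primes only. The error is then negligible on intervals whose length is any power of $\log x$, and it is small enough to be ignored inside an oscillatory integral. The sum becomes an integral of the exponential of a complex Gaussian field, against a weight formed from the small primes.

Stable laws for such exponentials are familiar from disordered systems. They occur for real supercritical chaos \cite{MRV1}, for the complex random energy model \cite{KK} and for complex branching Brownian motion \cite{MRV2,HK}, and they were conjectured for complex chaos in \cite{LRV}. We prove the version we need directly. In doing so we borrow barriers and entropic repulsion from the study of log-correlated maxima \cite{Ai,BDZ}, and the Stein--Tikhomirov method of deriving a differential equation for a characteristic function \cite{Ti}.

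Section 2 contains the statements, and Section 3 the Gaussian approximation. In Section 4 we prove a limit theorem for Gaussian integrals with a general deterministic weight. Sections 5 and 6 apply it for $\alpha\ge2$ and $\alpha<2$, respectively. Some random walk estimates are left to Section 7.

\section{The model and main results}

Let $(f(p))_p$ be independent and uniformly distributed on the unit circle, and extend $f$ completely multiplicatively. By Kronecker's theorem, the law of $S_\alpha(x)$ is the limit as $T\to\infty$ of the law of $\sum_{k\le x}d_\alpha(k)k^{-it}$, with $t$ uniform in $[0,T]$. Throughout we write $s=\frac12+it$ and
\[
F_x(t)=\prod_{p\le x}\big(1-f(p)p^{-s}\big)^{-1}.
\]
Logarithms and powers of $F_x$ are taken factor by factor.

A heuristic explains why there are two regimes. By Perron's formula, $S_\alpha(x)/\sqrt x$ is essentially $\frac1{2\pi}\int F_x(t)^\alpha x^{it}\,dt/s$. At height $|t|\approx(\log x)^\theta$, the largest peaks of $|F_x|$ have size about $(\log x)^{\sqrt{1+\theta}}$ and width $1/\log x$; see \cite{AOR,ADH}. Such a peak contributes $(\log x)^{\alpha\sqrt{1+\theta}-\theta-1}$. For $\alpha<2$ the best choice is $\theta=0$, and the limit should remember the small primes. For $\alpha>2$ it is $\theta=\alpha^2/4-1$, and on so long an interval the small primes should average out.

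\begin{definition}
Set
\[
b_\alpha(x)=\begin{cases}(\log x)^{\alpha-1}(\log\log x)^{-3\alpha/4},&1<\alpha<2,\\ (\log x)(\log\log x)^{-1/2},&\alpha=2,\\ (\log x)^{\alpha^2/4},&\alpha>2.\end{cases}
\]
For $0<\kappa<2$, let $\mathcal S_\kappa$ be a complex random variable, independent of $f$, such that $\E e^{i\Re(\xi\mathcal S_\kappa)}=e^{-|\xi|^\kappa}$ for all $\xi\in\C$.
\end{definition}

The variable $\mathcal S_1$ has the complex Cauchy density $\frac1{2\pi}(1+|z|^2)^{-3/2}$. It is the limit for all the classical divisor functions.

\begin{theorem}\label{th:cauchy}
For every $\alpha\ge2$ there is a constant $c_\alpha\in(0,\infty)$ such that, as $x\to\infty$,
\[
\frac{S_\alpha(x)}{\sqrt x\,b_\alpha(x)}\longrightarrow c_\alpha\mathcal S_1
\]
in distribution, jointly with $f$. In particular, for every $u\ge0$,
\[
\Prob\Big(\Big|\sum_{k\le x}d_2(k)f(k)\Big|>u\,\frac{c_2\sqrt x\log x}{\sqrt{\log\log x}}\Big)\longrightarrow\frac1{\sqrt{1+u^2}}.
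\]
\end{theorem}

For the remaining range we need the critical chaos of the Euler product. Put
\[
\mu_x(dt)=\frac{\sqrt{\log\log x}}{\log x}\,|F_x(t)|^2\,dt.
\]
These measures converge in law by \cite{SW1,SW2}. We use the following stronger statement from \cite[Theorems 1.1 and 1.3, Corollary 1.2]{GW3}. There is a random measure $\mu$ on $\R$, almost surely non-zero and without atoms, such that
\begin{equation}\label{eq:GW}
\int h\,d\mu_x\longrightarrow\int h\,d\mu<\infty\quad\text{in probability}
\end{equation}
whenever $h\ge0$ is continuous and $h(t)\ll(1+|t|)^{-a}$ for some $a>1$.

\begin{theorem}\label{th:stable}
For every $1<\alpha<2$ there is a constant $c_\alpha\in(0,\infty)$ such that, as $x\to\infty$,
\[
\frac{S_\alpha(x)}{\sqrt x\,b_\alpha(x)}\longrightarrow c_\alpha\Big(\int_\R\frac{\mu(dt)}{|\frac12+it|^{2/\alpha}}\Big)^{\alpha/2}\mathcal S_{2/\alpha}
\]
in distribution, jointly with $f$.
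\end{theorem}

\begin{remark}
For $1<\alpha<2$ and fixed $0<a<2/\alpha$, the result of \cite{Ham} is that $\E|S_\alpha(x)|^a\ll(\sqrt x\,b_\alpha(x))^a$. Theorem \ref{th:stable} and Fatou's lemma give the matching lower bound. By uniform integrability, the two results together show that the ratio of the two sides has a positive limit. We do not obtain a closed form for $c_\alpha$, nor a rate of convergence.
\end{remark}

The following notation is used in the rest of the paper:
\[
L=\log x,\qquad n=\log L,\qquad N=\lfloor n-n^{1/4}\rfloor,\qquad m=n-N,\qquad P=\exp(e^m).
\]
Implied constants may depend on $\alpha$. Given a complex Brownian motion $B$ with $\E|B_v|^2=v$, we define the entire function
\[
G(t)=\int_{e^m}^{L}e^{-itv}\,\frac{dB_v}{\sqrt v}.
\]
The next theorem lets us replace the primes between $P$ and $x$ by this field.

\begin{theorem}\label{th:coupling}
Fix $C>0$. For each large $x$ one can construct $B$, independent of $(f(p))_{p\le P}$, so that
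\[
\E\sup_{|t|\le L^C}\big|\log F_x(t)-\log F_P(t)-G(t)\big|\ll_C e^{-n^2/2}.
\]
\end{theorem}

We shall then condition on the primes up to $P$. The high peaks of the integrand form nearly independent clusters with uniform phases, and everything else cancels in mean square. The stable law is identified by scaling.

\section{A Gaussian approximation on long intervals}

We follow the scheme of \cite[Section 3]{SW1}. All our primes are large, so blocks of equal logarithmic length and a crude coupling are enough.

\begin{proof}[Proof of Theorem \ref{th:coupling}]
Divide $(e^m,L]$ into intervals $J_k$ of a common length $\Delta\in[e^{-n^2},2e^{-n^2}]$, and pick $v_k\in J_k$. Put
\[
\xi_k=\sum_{\log p\in J_k}\frac{f(p)}{\sqrt p},\qquad \gamma_k=\int_{J_k}\frac{dB_v}{\sqrt v}.
\]
We first compare $\xi_k$ with a complex Gaussian of the same variance. Smooth a $1$-Lipschitz test function at scale $\varepsilon$, and replace the summands by Gaussians one at a time. The expectation changes by $O(\varepsilon+\varepsilon^{-2}\sum_{p>P}p^{-3/2})$. By Kantorovich duality, the Wasserstein distance between the two laws is therefore $O(P^{-1/6})$. The prime number theorem gives
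\[
\E|\xi_k|^2-\E|\gamma_k|^2\ll\exp(-c\sqrt{\log P}).
\]
Hence there is a coupling with $\E|\xi_k-\gamma_k|\ll\exp(-c'e^{m/2})$. We perform these couplings independently of each other and of the small primes, and then sample $B$ conditionally on the $\gamma_k$. There are at most $Le^{n^2}$ blocks and $m\ge n^{1/4}$, so $\E\sum_k|\xi_k-\gamma_k|\ll e^{-n^2}$.

Three errors remain:
\[
\sum_k\sum_{\log p\in J_k}\frac{f(p)}{\sqrt p}(p^{-it}-e^{-itv_k}),\qquad \sum_k\int_{J_k}(e^{-itv}-e^{-itv_k})\frac{dB_v}{\sqrt v},\qquad \sum_{P<p\le x}\sum_{j\ge2}\frac{f(p)^j}{jp^{js}}.
\]
Let $E(t)$ be any one of them. Orthogonality gives $\E(|E(t)|^2+|E'(t)|^2)\ll nL^{2C+2}\Delta^2+P^{-1/2}$ for $|t|\le L^C$. The Sobolev inequality $\sup|E|^2\ll\int(|E|^2+|E'|^2)$ completes the proof.
\end{proof}

\section{Convergence to a stable law for Gaussian integrals}

In this section $x$ tends to infinity along a sequence, and $w=w_x$ is a deterministic, zero-free, complex $C^1$ function on $I=[-H,H]$, where $H=H_x\ge1$. We study
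\[
Z=L\int_IU(t)\,dt,\qquad U(t)=w(t)e^{\alpha G(t)+iLt}.
\]
Integrals in $t$ are over $I$ unless stated otherwise. Put
\[
\beta=\max(2,\alpha),\qquad\kappa=\beta/\alpha,\qquad\delta=\beta/2-1,\qquad\eta=1/10.
\]

Split $G$ into independent layers $g_1,\dots,g_N$, numbered from the highest frequencies downwards, and attach a walk to each point:
\[
g_j(t)=\int_{Le^{-j}}^{Le^{1-j}}e^{-itv}\frac{dB_v}{\sqrt v},\qquad Y_r(t)=\frac{\log|w(t)|}\alpha+r+\sum_{j>r}\Re g_j(t)\quad(0\le r\le N).
\]
The walk runs from $r=N$ to $r=0$. Its starting point $Y_N(t)=:-y(t)$ is deterministic, and $|U(t)|=e^{\alpha Y_0(t)}$. For fixed $t$, the process $\int e^{-itv}dB_v$ is again a complex Brownian motion. Hence all the $\Im g_j(t)$ and $\Re g_j'(t)$ are independent of the walk at $t$.

Let $\Prob_t$ be the probability measure with density proportional to $|U(t)|^\kappa=e^{\beta Y_0(t)}$, and let
\[
\rho(t)=L\,\E|U(t)|^\kappa=L|w(t)|^\kappa e^{\beta^2N/4}=e^{m+\delta^2N-\beta y(t)}.
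\]
Under $\Prob_t$ the layers remain independent, and the steps $Y_{r-1}(t)-Y_r(t)$ have law $\mathcal N(\delta,\frac12)$. If $\Phi$ is a function of $Y_r(t),\dots,Y_N(t)$, then
\begin{equation}\label{eq:one}
\E\Phi=L^{-1}\rho(t)\,e^{(1-\delta^2)r}\,\E_t\big[\Phi e^{-\beta Y_r(t)}\big].
\end{equation}

For two points, let $r=r(t,t')$ be $\lfloor\log(L|t-t'|)\rfloor$ truncated to $[0,N]$. We have $\E g_j(t)g_j(t')=0$, and integration by parts gives
\begin{equation}\label{eq:cov}
\big|\E g_j(t)\overline{g_j(t')}\big|\ll\frac{e^j}{L|t-t'|}\le e^{j-r}\qquad(1\le j\le r).
\end{equation}
So for bounded real $a,a'$,
\begin{equation}\label{eq:two}
\E\big[e^{aY_0(t)+a'Y_0(t')}\,\big|\,(g_j)_{j>r}\big]\ll e^{aY_r(t)+a'Y_r(t')}\,e^{(a^2/4-a+a'^2/4-a')r}.
\end{equation}

The chance that a walk produces a peak is described by a function $q$ and a majorant $\bar q$. If $\delta=0$, let
\[
q(y)=y_+N^{-3/2}e^{-y^2/N},\qquad\bar q(y)=(|y|+N^{1/9})N^{-3/2}\big(1+|y|/\sqrt N\big)^{-5/2}.
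\]
If $\delta>0$, let
\[
q(y)=N^{-1/2}e^{-(y-\delta N)^2/N},\qquad\bar q(y)=N^{-1/2}\big(1+|y-\delta N|/\sqrt N\big)^{-3/2}.
\]
In both cases $N^{-4}\ll\bar q(y)\ll1$ for $|y|\le N^2$. The following estimates are proved in Section 7.

\begin{proposition}\label{pr:walk}
Let $Y_N=-y$ and let the steps $Y_{j-1}-Y_j$ be independent with law $\mathcal N(\delta,\frac12)$. The following hold uniformly for $|y|\le N^2$, as $N\to\infty$.

\noindent{\bf(i)} For $b\ge1$ and $0\le r\le N$,
\[
\Prob\big(|Y_r|\le b,\ Y_j\le b+j^\eta\text{ for all }j>r\big)\ll(b+r)^{36}\,\bar q(y).
\]
{\bf(ii)} For fixed $b,J\ge1$,
\[
\Prob\big(|Y_0|\le b,\ Y_j\le b+j^\eta\text{ for all }j,\ Y_j>-j^\eta\text{ for some }j\ge J\big)\ll_b(J^{-\eta}+o(1))\,\bar q(y).
\]
{\bf(iii)} There is a function $V$ with $0<V(a)\ll1+|a|$ for $a<0$ such that, for fixed $J\ge0$ and uniformly over measurable $\Phi$ with $|\Phi(a)|\le e^{-|a|}$,
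\[
\E\big[\Phi(Y_J);\,Y_j\le0\text{ for all }j\ge J\big]=q(y)\int_{-\infty}^0\Phi(a)V(a)\,da+o(\bar q(y)).
\]
{\bf(iv)} If $\delta=0$, $|y|\le N^{1/3}$ and $|a|\le3N^\eta$, then
\[
\Prob\big(\max\nolimits_jY_j\le a\big)=\big((2+o(1))y_++O(N^\eta)\big)/\sqrt{\pi N}.
\]
\end{proposition}

\begin{definition}
Put $\lambda(t)=\rho(t)q(y(t))$, $\bar\lambda(t)=\rho(t)\bar q(y(t))$ and $\ell=e^{-m/2}$. The sequence of weights is \emph{admissible with mass} $\Lambda\in(0,\infty)$ if
\begin{itemize}
\item[(W1)] $\sup|y|=O(N)$, and $\sup|w'/w|\le N^2e^m$ for large $x$;
\item[(W2)] $L\int|w|\to0$;
\item[(W3)] $\int\bar\lambda=O(1)$ and $\sup_t\int_{|t'-t|\le3\ell}\bar\lambda(t')\,dt'\to0$;
\item[(W4)] $\int\lambda\to\Lambda$.
\end{itemize}
\end{definition}

\begin{proposition}\label{pr:main}
There is a constant $C_\alpha\in(0,\infty)$ such that for every admissible sequence and every $\xi\in\C$,
\[
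\E e^{i\Re(\xi Z)}\longrightarrow\exp(-C_\alpha\Lambda|\xi|^\kappa).
\]
\end{proposition}

Two observations will be used repeatedly. First, multiplying $w$ by $\xi\ne0$ multiplies $\rho$ by $|\xi|^\kappa$ and shifts $y$ by a constant. A fixed shift changes $q$ by $o(\bar q)$ and $\bar q$ by a bounded factor. Therefore
\begin{equation}\label{eq:scale}
\xi w\text{ is admissible with mass }|\xi|^\kappa\Lambda.
\end{equation}
Second, admissible sequences exist. Take
\begin{equation}\label{eq:example}
w(t)=w_0(1+it/H_0)^{-2},
\end{equation}
where $w_0>0$ is determined by $y(0)=\delta N+\sqrt N$, and $H_0=1/\lambda(0)$. Then $H_0\to\infty$ and $H_0\le L^{O(1)}$. We take $H=L^C$ with a large constant $C$, so that (W1) holds. We have $\rho(t)=\rho(0)(1+t^2/H_0^2)^{-\kappa}$ and $\sup\bar q\ll q(y(0))$. This gives (W3), and also (W4) with $\Lambda=\int_\R(1+u^2)^{-\kappa}du$. Finally, $L\int|w|$ equals $e^{(1-\alpha)N+O(\sqrt N)}$ if $\alpha\le2$ and $e^{-\alpha^2N/4}\int\rho$ if $\alpha>2$, so (W2) holds.

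We begin the proof by placing a barrier above all the walks. For $A\ge1$ let
\[
\cB_r(t)=\{Y_j(t)\le A+j^\eta\text{ for }r\le j\le N\},\qquad\Omega_A=\bigcap_{t\in I}\cB_0(t).
\]
We write $\chi(a)=\min(1,a_+)$.

\begin{lemma}\label{le:barrier}
Under {\rm(W1)}, we have $\Prob(\Omega_A^c)\ll e^{-A}\int\bar\lambda$ for large $x$, uniformly in $A\ge1$.
\end{lemma}

\begin{proof}
Suppose that $r$ is the largest index at which the barrier is crossed for some $t$. Then $\cB_{r+1}(t)$ holds for every $t$. Also $h(t)=\chi(Y_r(t)-A-r^\eta+1)$ takes the value $1$, so $\int(h+|h'|)\ge1$. Hence
\[
\Prob(\Omega_A^c)\le\sum_{r=0}^N\int\E\big[1+|Y_r'(t)|;\ \cB_{r+1}(t),\ Y_r(t)>A+r^\eta-1\big]\,dt.
\]
The derivative is independent of the walk at $t$, and
\[
\E(1+|Y_r'(t)|)\ll Le^{-r}+N^2e^m\ll(r+1)^2Le^{-r}.
\]
Apply \eqref{eq:one}, split the range of $Y_r(t)$ into unit intervals, and use Proposition \ref{pr:walk}(i). The $r$th term is $\ll(A+r)^{38}e^{-2A-2r^\eta}\int\bar\lambda$, and we sum over $r$.
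\end{proof}

Since $2\alpha>\beta$, the same two tools give
\begin{equation}\label{eq:square}
\E\big[e^{2\alpha Y_r(t)};\cB_r(t)\big]\ll_AL^{-1}e^{r+O(r^\eta)}\,\bar\lambda(t).
\end{equation}

We next keep only the points where $|U|$ is not small and the walk stays well below the barrier. For $K\ge D\ge1$ define
\[
\vartheta(t)=\chi\big(Y_0(t)+D\big)\,\chi\big(K-\max_r(Y_r(t)+r^\eta)\big),\qquad Z_{D,K}=L\int\vartheta U,\qquad\cM=L\int\vartheta.
\]

\begin{lemma}\label{le:trunc}
For each $\varepsilon>0$ there are $D,K$ such that every admissible sequence satisfies
\[
\limsup\Prob(|Z-Z_{D,K}|>\varepsilon)\le\varepsilon\limsup\int\bar\lambda.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:barrier} we may fix a large $A$ and work on $\Omega_A$. There $Z-Z_{D,K}=L\int\vartheta_1U+L\int\vartheta_2U$, where
\[
\vartheta_1=\one_{\cB_0}\big(1-\chi(Y_0+D)\big),\qquad\vartheta_2=\one_{\cB_0}\big(\chi(Y_0+D)-\vartheta\big).
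\]
We estimate the first integral in mean square. Write $\Gamma(t,t')=\E[\vartheta_1(t)U(t)\vartheta_1(t')\overline{U(t')}]$ and $r=r(t,t')$.

Condition on the walks at $t$ and $t'$. For $j\le r$, the real and imaginary parts of $g_j(t)$ and $g_j(t')$ have covariance matrix $\frac12\mathrm{Id}+O(e^{j-r})$, by \eqref{eq:cov}. So the conditional variance of $\Im(g_j(t)-g_j(t'))$ is at least $1-O(e^{j-r})$. As the layers are independent, the conditional expectation of $e^{i\alpha\Im(G(t)-G(t'))}$ is $O(e^{-\alpha^2r/2})$. Combining this with \eqref{eq:two} gives
\[
|\Gamma(t,t')|\ll e^{-2\alpha r}\,\E\big[e^{\alpha Y_r(t)+\alpha Y_r(t')};\cB_r(t)\cap\cB_r(t')\big].
\]
For $r=N$ the right side is at most $|w(t)w(t')|$. By (W2) these pairs contribute $o(1)$ to $L^2\iint|\Gamma|$. For a given $r<N$ the set of possible $t'$ has measure $O(e^r/L)$. The inequality $2ab\le a^2+b^2$ and \eqref{eq:square} then bound the contribution by
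\[
O_A\Big(e^{-(2\alpha-2)r+O(r^\eta)}\int\bar\lambda\Big).
\]
This is summable because $\alpha>1$. So the pairs with $r\ge r_0$ are negligible when $r_0$ is large.

The pairs with $r<r_0$ contribute $\ll e^{r_0}L\int\E[\vartheta_1|U|^2]$. On the support of $\vartheta_1$ we have $Y_0\le1-D$. By \eqref{eq:one} and Proposition \ref{pr:walk}(i), this contribution is $\ll_Ae^{r_0}D^{36}e^{-(2\alpha-\beta)D}\int\bar\lambda$, which is negligible for large $D$.

Finally take $J$ large and $K\ge\max(D,A+2J^\eta+1)$. If $\vartheta_2(t)\ne0$, the event in Proposition \ref{pr:walk}(ii) occurs with $b=\max(A,D)$. Hence $\E\,L\int\vartheta_2|U|\ll_{A,D}(J^{-\eta}+o(1))\int\bar\lambda$.
\end{proof}

In the next two lemmas $D$ and $K$ are fixed, and implied constants may depend on them.

\begin{lemma}\label{le:pairs}
Let the weights be admissible. If $\Xi$ is a function of $g_1,\dots,g_j$, then
\begin{equation}\label{eq:local}
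L\,\E\big[\vartheta(t)|\Xi|\big]\ll j^{36}(\E_t|\Xi|^2)^{1/2}\,\bar\lambda(t).
\end{equation}
Moreover, with $r=r(t,t')$,
\begin{equation}\label{eq:pairs}
L^2\,\E[\vartheta(t)\vartheta(t')]\ll\begin{cases}Le^{-r-r^\eta}\bar\lambda(t),&r<N,\\ \bar\lambda(t)\bar\lambda(t'),&r=N.\end{cases}
\end{equation}
In particular $\E\cM^2=O(1)$.
\end{lemma}

\begin{proof}
If $\vartheta(t)\neq0$, then $|Y_0(t)|\le K$ and $Y_i(t)\le K-i^\eta$ for all $i$. To get \eqref{eq:local}, pass to $\Prob_t$ and condition on $g_1,\dots,g_j$. Apply Proposition \ref{pr:walk}(i) at index $j$ with $b=K+|Y_0-Y_j|$, and then Cauchy--Schwarz. Taking $\Xi=1$ also proves \eqref{eq:pairs} for $r=0$.

For $1\le r<N$ we have
\[
\vartheta(t)\vartheta(t')\ll e^{(\beta+1/r)Y_0(t)+2Y_0(t')}\,\one\{Y_r(t')\le K-r^\eta,\ Y_j(t)\le K\text{ for }j\ge r\}.
\]
By \eqref{eq:two} and \eqref{eq:one}, the expectation is
\[
\ll L^{-1}\rho(t)e^{-r-2r^\eta}\,\E_t\big[e^{Y_r/r};\,Y_j\le K\text{ for }j\ge r\big]\ll L^{-1}r^{37}e^{-r-2r^\eta}\bar\lambda(t).
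\]

For $r=N$, tilt the measure by $|U(t)U(t')|^\kappa$. By \eqref{eq:cov} the normalizing constant is $\ll\rho(t)\rho(t')/L^2$, and the mean of each walk is within $O(1)$ of its mean under the one-point tilt. The $j$th steps of the two walks have correlation $\pm a_j$, where $0\le a_j\ll e^{j-N}$. After centering we may write them as
\[
\sqrt{1-a_j}\,X_j+\sqrt{a_j}\,X_j''\qquad\text{and}\qquad\sqrt{1-a_j}\,X_j'\pm\sqrt{a_j}\,X_j'',
\]
with independent $\mathcal N(0,\frac12)$ variables. Given $X''$, the walks are independent. The variable $\Delta=\sum\sqrt{a_j}|X_j''|$ has bounded moments of every order. Replacing $X''$ by an independent copy moves each walk uniformly by at most $\Delta+O(1)$, with probability at least $\frac12$. So Proposition \ref{pr:walk}(i) bounds the conditional probability that $\vartheta(t)\ne0$ by $O((1+\Delta)^{36}\bar q(y(t)))$, and similarly at $t'$. Multiply these bounds and average over $X''$.
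\end{proof}

\begin{lemma}\label{le:ode}
There is a number $\psi_{D,K}\ge0$ such that $\E e^{i\Re Z_{D,K}}\to e^{-\Lambda\psi_{D,K}}$ for every admissible sequence.
\end{lemma}

\begin{proof}
Let $\zeta(t)=\vartheta(t)\Re U(t)$. We have $|\zeta|\ll\vartheta\ll|U|^\kappa$. As a function of the vector $(\log w(t)+iLt,g_1(t),\dots,g_N(t))$, the quantity $\zeta(t)$ is Lipschitz for the $\ell^1$ norm, with a constant independent of $N$.

We first approximate $\zeta$ by a field with finite range of dependence. By Plancherel's theorem we may write $g_j(t)=\int_\R k_j(t-u)\mathcal W(du)$, where $\mathcal W$ is a complex white noise and
\[
k_j(u)=\frac1{\sqrt{2\pi}}\int_{Le^{-j}}^{Le^{1-j}}e^{-iuv}\frac{dv}{\sqrt v}\ll\frac{e^{-m/2}}{|u|}.
\]
A tilde will indicate that every $k_j$ has been restricted to $[-\ell,\ell]$. Then $\E|g_j-\tilde g_j|^2\ll e^{-m/2}$ and $\E|\tilde U|^\kappa\le\E|U|^\kappa$. Tilting by $|U(t)|^\kappa$ or $|\tilde U(t)|^\kappa$ shifts the mean of $g_j(t)-\tilde g_j(t)$ by $O(\sqrt Ne^{-m/4})$. Now
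\[
|\zeta-\tilde\zeta|\ll(|U|^\kappa+|\tilde U|^\kappa)\sum_j|g_j-\tilde g_j|,
\]
and $\int\rho\ll N^4\int\bar\lambda$. So $\mathcal E=L\int|\zeta-\tilde\zeta|$ satisfies $\E\mathcal E\ll N^6e^{-m/4}$. Since $\E\cM^2=O(1)$, it follows that
\begin{equation}\label{eq:tilde}
\E\mathcal E+\E[\cM\min(1,\mathcal E)]\to0.
\end{equation}

Let $\Sigma=L\int\zeta$ and $\varphi(\tau)=\E e^{i\tau\Sigma}$ for $0\le\tau\le1$. Then
\[
\varphi'(\tau)=iL\int\E[\zeta(t)e^{i\tau\Sigma}]\,dt.
\]
Fix a large $R$. Let $\Sigma_t^{\rm near}$ and $\Sigma_t^{\rm far}$ be the parts of $\Sigma$ coming from $|t'-t|\le R/L$ and $|t'-t|>3\ell$. By \eqref{eq:pairs} and (W3), we may replace $\Sigma$ by $\Sigma_t^{\rm near}+\Sigma_t^{\rm far}$ in the last display at a cost $O(\varepsilon_R)+o(1)$, where $\varepsilon_R=\sum_{r\ge\log R-1}e^{-r^\eta}$. By \eqref{eq:tilde} we may add or remove tildes at a cost $o(1)$. With tildes, the far part is independent of $\tilde\zeta(t)$ and of the near part. Also $\E e^{i\tau\Sigma_t^{\rm far}}=\varphi(\tau)+o(1)$ uniformly in $t$, by \eqref{eq:local} and (W3). Hence
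\[
\varphi'(\tau)=\gamma(\tau)\varphi(\tau)+O(\varepsilon_R)+o(1),\qquad\gamma(\tau)=iL\int\E\big[\zeta(t)e^{i\tau\Sigma_t^{\rm near}}\big]dt.
\]
The function $\gamma$ is bounded independently of $R$. Therefore
\begin{equation}\label{eq:ode}
\varphi(1)=\exp\Big(\int_0^1\gamma(\tau)\,d\tau\Big)+O(\varepsilon_R)+o(1).
\end{equation}

It remains to evaluate $\gamma$. By (W3) we may ignore $t$ within $R/L$ of the endpoints of $I$. For other $t$ we have $\Sigma_t^{\rm near}=\int_{-R}^R\zeta(t+h/L)\,dh$. Fix a large $J$. In this integral, freeze $w$ and the layers $g_j$ with $j>J$ at their values at $t$. For $|h|\le R$ we have
\[
\E_t|g_j(t+h/L)-g_j(t)|^2\ll R^2e^{-2j}.
\]
So by \eqref{eq:local} and (W1), freezing changes $\gamma$ by $O(R^2e^{-J/2})+o(1)$.

Let $\Theta$ be the frozen version of $e^{-\beta Y_0(t)}\zeta(t)e^{i\tau\Sigma_t^{\rm near}}$, with the further change that every maximum in $\vartheta$ is restricted to $r<J$. This change has no effect if $Y_j(t)\le-j^\eta$ for all $j\ge J$. Thus the frozen expression equals $\Theta\,\one\{Y_j(t)\le0\text{ for }j\ge J\}$ outside the event in Proposition \ref{pr:walk}(ii) with $b=K$. Both are bounded, and so
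\[
\gamma(\tau)=i\int\rho(t)\,\E_t\big[\Theta;\,Y_j\le0\text{ for }j\ge J\big]dt+O(R^2e^{-J/2}+J^{-\eta})+o(1).
\]

Now $\Theta$ is a fixed function of three objects: the value $Y_J(t)$, the argument of $w(t)\exp(iLt+\alpha\sum_{j>J}g_j(t))$, and the processes $h\mapsto g_j(t+h/L)$ for $j\le J$. Under $\Prob_t$ the last two are independent of each other and of $(Y_j(t))_{j\ge J}$. The argument is a Gaussian of variance $\alpha^2(N-J)/2$ reduced modulo $2\pi$, so its density is uniformly $(1+o(1))/2\pi$. By Brownian scaling, the law of the processes depends on neither $x$, $t$ nor $w$.

Average $\Theta$ over these processes and a uniform argument. The result is $\Phi_\tau(Y_J)$, where $\Phi_\tau$ does not depend on $x$, $t$ or $w$. Since $\Theta$ vanishes unless $|Y_0|\le K$, we have $\Phi_\tau(a)\ll_Je^{-|a|}$. Proposition \ref{pr:walk}(iii) and (W4) give
\[
\int_0^1\gamma(\tau)\,d\tau=-\Lambda\psi^{R,J}+O(R^2e^{-J/2}+J^{-\eta})+o(1),
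\]
with a number $\psi^{R,J}$ that is independent of the weights.

Take $J=R$. The example \eqref{eq:example} shows that $\psi^{R,R}$ stays bounded as $R\to\infty$. Let $\psi_{D,K}$ be a limit point. Then \eqref{eq:ode} gives the stated convergence. Replacing $w$ by $-w$ conjugates $\varphi(1)$ and preserves the mass, and by \eqref{eq:scale} every positive mass occurs. So $e^{-\Lambda\psi_{D,K}}\in[-1,1]$ for all $\Lambda>0$, which forces $\psi_{D,K}\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:main}]
Take pairs $(D,K)$ from Lemma \ref{le:trunc} with $\varepsilon\to0$. Along a subsequence, $\psi_{D,K}$ tends to some $C_\alpha\in[0,\infty]$. By Lemma \ref{le:ode}, $\E e^{i\Re Z}\to e^{-C_\alpha\Lambda}$ for every admissible sequence. Applying this to $\xi w$ and using \eqref{eq:scale} gives the stated formula for $\xi\neq0$. Lemmas \ref{le:trunc} and \ref{le:pairs} show that $Z$ is tight, so $C_\alpha<\infty$.

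To prove $C_\alpha>0$, it suffices to show that $Z$ does not tend to zero in probability for the weight \eqref{eq:example}. Put $u=we^{\alpha G}$ on the whole real line, and
\[
\cZ(\omega)=L\int_\R u(t)e^{i\omega Lt}dt.
\]
If the exponent in $H=L^C$ is large, then $\E\,L\int_{|t|>H}(|u|+|u|^2)\to0$. Hence $Z-\cZ(1)\to0$ in probability. Also $L\int_\R|u|^2$ is tight, by Lemma \ref{le:barrier} and \eqref{eq:square}.

Write $G=G^\flat+G^\sharp$, where $G^\sharp$ contains the frequencies $v\in[L/2,L]$, and expand $e^{\alpha G}$ as a double power series. The stationary process $(G^\flat)^j(G^\sharp)^k$ has its spectral measure on the frequencies $v\ge kL/2$. Moreover $\int_\R w(t)e^{itv}dt=0$ for $v\le0$. So this term makes no contribution to $\cZ(\omega)$ when $\omega\le k/2$. It follows that $\cZ$ vanishes on $(-\infty,0]$, that its restriction to $[0,\frac12]$ depends only on $G^\flat$, and that
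\[
\cZ(1)=L\int_\R we^{\alpha G^\flat+iLt}dt+\alpha\int_{L/2}^L\cZ(1-v/L)\frac{dB_v}{\sqrt v}.
\]
Given $G^\flat$, this is a complex Gaussian of variance at least $\int_0^{1/2}|\cZ|^2$. It is therefore enough to show that this integral does not tend to zero in probability.

Fix a large $\sigma$. The function $u$ is holomorphic in the lower half-plane and almost surely integrable on horizontal strips there. Shifting the contour and using Plancherel's theorem, we get
\begin{equation}\label{eq:planch}
2\pi L\int_\R|u(t-i\sigma/L)|^2dt=\int_0^\infty|\cZ(\omega)|^2e^{-2\sigma\omega}d\omega\le\int_0^{1/2}|\cZ|^2+2\pi e^{-\sigma}L\int_\R|u|^2.
\end{equation}

Take $D=2$ and $K$ large. Apply Proposition \ref{pr:walk}(iii) to the event $\{Y_0\ge-1,\ \max_jY_j\le0\}$, and use part (ii) to discard the portion where $\vartheta\ne1$. This gives $\liminf\E\cM>0$. As $\E\cM^2=O(1)$, there is $c>0$ with $\Prob(\cM\ge c)\ge c$ for large $x$.

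Next, $\E_t|g_j(t-i\sigma/L)-g_j(t)|^2\ll\min(1,\sigma e^{-j})^2$. So \eqref{eq:local} yields
\[
\E\,L\int\vartheta(t)\,|G(t-i\sigma/L)-G(t)|\,dt\ll(\log\sigma)^{37}.
\]
For large $\sigma$, with probability at least $c/2$, the measure $L\vartheta(t)dt$ thus gives mass at least $c/2$ to the set where $|G(t-i\sigma/L)-G(t)|\le\sqrt\sigma$. On this event the left side of \eqref{eq:planch} is $\gg e^{-2\alpha\sqrt\sigma}$. The last term of \eqref{eq:planch} is $e^{-\sigma}$ times a tight variable. For a sufficiently large fixed $\sigma$, the integral $\int_0^{1/2}|\cZ|^2$ is therefore bounded away from zero with probability at least $c/4$.
\end{proof}

\section{The small primes and the Cauchy law}

We return to the arithmetic sum. From now on
\[
H=L^{2\alpha^4},\qquad w(t)=\frac{F_P(t)^\alpha}{sL\,b_\alpha(x)},
\]
and $G$ is the field from Theorem \ref{th:coupling}. The weight is now random, but independent of $G$.

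\begin{lemma}\label{le:reduce}
Let $\alpha>1$. Then $S_\alpha(x)/(\sqrt x\,b_\alpha(x))-Z/2\pi$ and $L\int|w|$ tend to zero in probability. The bounds in {\rm(W1)} hold, with a deterministic constant, with probability tending to one.
\end{lemma}

\begin{proof}
For $z>0$ the truncated Perron formula reads
\[
\frac1{2\pi}\int_{-H}^H\frac{z^{it}}s\,dt=z^{-1/2}\one_{z\ge1}+O\big(\min\{1,(H|\log z|)^{-1}\}\big).
\]
By orthogonality,
\[
\E\Big|\frac{S_\alpha(x)}{\sqrt x}-\frac1{2\pi}\int F_x(t)^\alpha x^{it}\frac{dt}s\Big|^2\ll\sum_k\frac{d_\alpha(k)^2}k\min\{1,(H\log(x/k))^{-2}\},
\]
where $k$ runs over the integers with no prime factor above $x$. The terms with $|\log(x/k)|>H^{-1/2}$ contribute $O(L^{\alpha^2}/H)$. By Cauchy--Schwarz the others contribute $O(H^{-1/4}L^{\alpha^4/2})$. Both bounds are $O(1)$, while $b_\alpha(x)\to\infty$.

Mertens' theorem gives, for fixed real $a$ and $z\to\infty$,
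\begin{equation}\label{eq:moment}
\E|F_z(t)|^a=\prod_{p\le z}\sum_{j\ge0}\frac{d_{a/2}(p^j)^2}{p^j}\sim\mathfrak c(a)(\log z)^{a^2/4},\qquad\mathfrak c(a)>0.
\end{equation}
Thus $\E\int|F_x|^\alpha|s|^{-1}dt\le L^{O(1)}$, and Theorem \ref{th:coupling} lets us replace $F_x^\alpha$ by $F_P^\alpha e^{\alpha G}$. Also $\E\,L\int|w|\ll ne^{O(m)}/b_\alpha(x)\to0$.

For $j=0,1,2$, the function $T_j=e^{-jm}(\log F_P)^{(j)}$ is a sum of independent centered terms of size $O(p^{-1/2})$. By Hoeffding's inequality, the $L^k(\Prob)$ norm of $T_j(t)$ is $O(\sqrt{km})$. For $j=0,1$ we have
\[
\sup|T_j|^k\le\int\big(|T_j|^k+ke^m|T_j|^{k-1}|T_{j+1}|\big).
\]
Taking $k=\lceil n\rceil$ gives $\E\sup|T_j|\ll\sqrt{nm}=o(n)$, and (W1) follows.
\end{proof}

It remains to check (W3) and (W4). We shall show that $\int\lambda$ converges in probability to some $\Lambda\in(0,\infty)$, that $\int\bar\lambda$ is dominated by a quantity that converges in probability, and that the supremum in (W3) tends to zero in probability. Every sequence of values of $x$ then has a subsequence along which the weights are almost surely admissible. Proposition \ref{pr:main} gives
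\begin{equation}\label{eq:final}
\E\big[e^{i\Re(\xi Z)}\,\big|\,(f(p))_{p\le P}\big]\longrightarrow\exp(-C_\alpha\Lambda|\xi|^\kappa)\quad\text{in probability}.
\end{equation}
Since $P\to\infty$, this implies convergence jointly with $f$.

The scale is deterministic for $\alpha\ge2$ because of the following law of large numbers. Write $\Pi(t)=|F_P(t)|^\alpha e^{-\alpha^2m/4}$ and $T=\exp(n^{2/5})$.

\begin{lemma}\label{le:lln}
We have $\frac1T\int_0^T\Pi(t)\,dt\to\mathfrak c(\alpha)$ in mean square.
\end{lemma}

\begin{proof}
Expand each Euler factor in a Fourier series. This gives $\Pi(t)/\E\Pi(t)=\sum_ra_rf(r)r^{-it}$, summed over positive rationals composed of primes up to $P$. The coefficients are real and multiplicative, with $a_1=1$ and $a_{p^k}^2\ll|k|^{O(1)}p^{-|k|}$ for $k\ne0$. In particular $\sum a_r^2=e^{O(m)}$. By \eqref{eq:moment} it suffices to show that
\[
\sum_{r\ne1}a_r^2\min\{1,(T\log r)^{-2}\}\to0.
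\]
The terms with $|\log r|>T^{-1/2}$ contribute $e^{O(m)}/T$. For the others, put $Q=\exp(n^{3/10})$.

Suppose first that $r=p^kr'$ with $p>Q$, $k\ne0$ and $r'$ free of $p$. Given $r'$ and $k=\pm1$, the number $\log p$ lies in an interval of length $2T^{-1/2}$. So the sum of $a_{p^k}^2$ over all possible $p$ and $k$ is $O(Q^{-1}+T^{-1/2})$. These terms contribute $e^{O(m)}/Q=o(1)$.

In the remaining terms $r=k/k'$ is composed of primes up to $Q$, and $kk'\ge T^{1/2}$ in lowest terms. Inserting the factor $(kk'T^{-1/2})^{1/\log Q}\ge1$ bounds their sum by $T^{-1/(2\log Q)}(\log Q)^{O(1)}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cauchy}]
Here $\beta=\alpha$ and $\kappa=1$. We have $\rho=\Pi/|s|$ if $\alpha>2$, and $\rho=\sqrt n\,\Pi/|s|$ if $\alpha=2$. Put $v=(y-\delta N)/\sqrt N$. Then $v=v_0-N^{-1/2}\log|F_P|$, with the deterministic function
\[
v_0(t)=\frac{\log|s|-(\alpha^2/4-1)n}{\alpha\sqrt N}+o(1).
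\]
The last term does not depend on $t$. For a Lipschitz function $\Psi$ with $|\Psi(v)|+|\Psi'(v)|\ll(1+|v|)^{-3/2}$, consider
\[
\mathcal I(\Psi)=\frac1{\sqrt N}\int\Pi(t)\Psi(v(t))\frac{dt}{|s|}.
\]
We have $\int\lambda=(1+o(1))\mathcal I(\Psi)$, where $\Psi(v)=e^{-v^2}$ if $\alpha>2$ and $\Psi(v)=v_+e^{-v^2}$ if $\alpha=2$. Also $\bar\lambda$ is at most twice the integrand of $\mathcal I((1+|v|)^{-3/2})$.

Tilt the measure by $\Pi(t)$. By \eqref{eq:moment} with $a=\alpha\pm1$, the variable $\log|F_P(t)|$ then has $j$th absolute moment $O_j(m^j)$. Moreover,
\[
|\Psi(v)-\Psi(v_0)|\ll|v-v_0|(1+|v-v_0|)^2(1+|v_0|)^{-3/2}.
\]
Replacing $v$ by $v_0$ therefore changes $\mathcal I(\Psi)$ by $O(m/\sqrt N)$ in $L^1(\Prob)$.

Consider the deterministic function $N^{-1/2}|s|^{-1}\Psi(v_0(t))\one_I(t)$. Its $L^1$ norm is bounded, and is $O(n^{-1/10})$ on $|t|\le T^2$. On $|t|>T^2$ its total variation is $O(T^{-2})$. So it differs by $o(1)$ in $L^1(\R)$ from a function that is constant on each interval $[kT,(k+1)T)$. Lemma \ref{le:lln} and the stationarity of $\Pi$ now give
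\[
\mathcal I(\Psi)\longrightarrow2\alpha\,\mathfrak c(\alpha)\int\Psi(v)\,dv\quad\text{in probability},
\]
where the integral is over $\R$ if $\alpha>2$ and over $(0,\infty)$ if $\alpha=2$. This proves (W4) with a deterministic $\Lambda>0$, and the first half of (W3).

For the second half, \eqref{eq:moment} gives
\[
\E\int_{|t|\le2T}\bar\lambda\ll n^{-1/10},\qquad\sum_{|k|\ge T}\E\Big(\int_{[k,k+1]\cap I}\bar\lambda\Big)^2\ll\frac{e^{O(m)}}T.
\]
Both bounds tend to zero. The theorem follows from \eqref{eq:final} and Lemma \ref{le:reduce}.
\end{proof}

\section{The critical measure and the range $1<\alpha<2$}

Now $\beta=2$, $\delta=0$ and $\kappa=2/\alpha>1$. The integral $\int\lambda$ is a version of the derivative martingale at scale $P$. We identify its limit by comparing it with $\mu_x$, using a truncated second moment as in \cite{AS,DRSV}. We write $O_\Prob$ and $o_\Prob$ for bounds in probability.

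\begin{proof}[Proof of Theorem \ref{th:stable}]
The definitions give
\[
\rho(t)\,dt=e^{m-2y(t)}dt=n^{3/2}m^{-1/2}|s|^{-\kappa}\mu_P(dt).
\]
So $\int\rho=O_\Prob(n^{11/8})$ by \eqref{eq:GW}. Let $I_0=\{t\in I:N^{1/9}\le y(t)\le N^{1/3}\}$. We first dispose of its complement.

With probability tending to one there is no $t$ with $y(t)<-N^{1/9}$. Indeed, by (W1) such a point would force $\int\rho\gg N^{-2}\exp(2N^{1/9})$. Next,
\begin{equation}\label{eq:outside}
N^{1/9-3/2}\int\rho=o_\Prob(1),\qquad\E\int_{y>N^{1/3}}\rho\le e^{-\varepsilon N^{1/3}}\E\int\rho e^{\varepsilon y}\le e^{-\varepsilon N^{1/3}+O(m)}.
\end{equation}
Here $\varepsilon>0$ is fixed with $2-\varepsilon>\alpha$, and we used \eqref{eq:moment}. Hence $\int_{I\setminus I_0}(\lambda+\bar\lambda)=o_\Prob(1)$. On $I_0$ we have $\lambda=(1+o(1))\rho yN^{-3/2}$ and $\bar\lambda\le3\lambda$.

Fix a continuous $h:\R\to[0,1]$. By Theorem \ref{th:coupling}, and a first moment bound for $|t|>H$,
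\[
\int_\R h|s|^{-\kappa}d\mu_x=\frac Ln\int he^{2Y_0}dt+o_\Prob(1).
\]
Condition on the primes up to $P$. We may assume (W1) and $\int\rho\le n^2$. By Lemma \ref{le:barrier} with $A=N^\eta$, we may insert the indicator of $\{\max_jY_j(t)\le2N^\eta\}$ on the right. Now take first moments using \eqref{eq:one}, Proposition \ref{pr:walk}(iv) and \eqref{eq:outside}. They show that we can restrict to $I_0$ and lower the barrier to $-N^\eta$, at a cost $o_\Prob(1+\int\lambda)$. We are left with
\[
\mathcal K=\frac Ln\int_{I_0}he^{2Y_0}\one\{\max\nolimits_jY_j\le-N^\eta\}\,dt,\qquad\E\mathcal K=\frac{2+o(1)}{\sqrt\pi}\int_{I_0}h\lambda.
\]

To bound the variance, first consider pairs with $|t-t'|\le ne^{-m}$. With $r=r(t,t')$, \eqref{eq:two} and \eqref{eq:one} give
\[
\E\big[e^{2Y_0(t)+2Y_0(t')};Y_r(t')\le-N^\eta\big]\ll L^{-1}\rho(t)e^{-r-2N^\eta}.
\]
So these pairs contribute $O(e^{-2N^\eta}\int\rho)=o(1)$ to $\E\mathcal K^2$.

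For the other pairs, the covariances in \eqref{eq:cov} have absolute sum $O(1/n)$. Tilt by $e^{2Y_0(t)+2Y_0(t')}$. The normalizing constant is $(1+o(1))\rho(t)\rho(t')/L^2$. By regressing the steps of one walk on those of the other, we can couple the two walks with independent centered walks to within distance $1$, outside an event of probability $O(N^{-10})$. Proposition \ref{pr:walk}(iv) then gives
\[
\E\mathcal K^2\le(1+o(1))(\E\mathcal K)^2+o(1).
\]
Chebyshev's inequality now yields
\[
\int_\R h|s|^{-\kappa}d\mu_x=\frac2{\sqrt\pi}\int h\lambda+o_\Prob\Big(1+\int\lambda\Big).
\]

Taking $h=1$ and using \eqref{eq:GW}, we see that $\int\lambda$ is tight. The same identity for general $h$ shows that $\lambda(t)dt$ converges weakly in probability to $\frac{\sqrt\pi}2|s|^{-\kappa}\mu(dt)$. This measure is finite, non-zero and without atoms. Since $\bar\lambda\le3\lambda$ outside a set of negligible $\bar\lambda$-mass, (W3) and (W4) follow, with
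\[
\Lambda=\frac{\sqrt\pi}2\int_\R|s|^{-2/\alpha}\mu(dt).
\]
We conclude by \eqref{eq:final} and Lemma \ref{le:reduce}.
\end{proof}

\section{Proof of Proposition \ref{pr:walk}: Gaussian walks below a barrier}

These estimates are of a classical kind; compare \cite{Ai,BDZ}. We include a proof because we need them with the particular majorant $\bar q$.

Let $W$ be a walk from $0$ with $\mathcal N(\delta,\frac12)$ steps. Joining its values by independent Brownian bridges gives a Brownian motion with drift $\delta$ and variance $\frac12$ per unit time. Up to time $N$, this stays within $\log N$ of the linear interpolation of the walk, outside an event of probability $O(N^{-10})$ that is independent of the walk. Part (iv) follows at once from this and the reflection principle.

The first step in the next lemma is the martingale argument of Novikov \cite{No}.

\begin{lemma}\label{le:ballot}
Let $\delta=0$ and $b'\ge1$, and let $\nu$ be the first $i$ with $W_i<-b'-i^\eta$. Then
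\begin{equation}\label{eq:b1}
\Prob(\nu>k)\ll b'/\sqrt k,\qquad\E[W_k^2;\nu>k]\ll b'\sqrt k.
\end{equation}
If also $1\le b\le\min(b',\sqrt k)$, then for $v\in\R$,
\begin{equation}\label{eq:b2}
\Prob(\nu>k,\ |W_k-v|\le b)\ll bb'\min\big\{(|v|+b'+k^\eta)k^{-3/2},\,v^{-2}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
The expected overshoot at time $\nu$ is bounded. Harris's inequality and optional stopping give
\[
\sqrt k\,\Prob(\nu>k)\ll\E[W_k^+;\nu>k]\le\E W_{k\wedge\nu}^-\ll b'+\E(k\wedge\nu)^\eta.
\]
Put $a=\max_{i\le k}\sqrt i\,\Prob(\nu>i)$. Then $\E(k\wedge\nu)^\eta\ll1+a^{2\eta}$, so $a\ll b'+a^{2\eta}$ and hence $a\ll b'$. The second bound in \eqref{eq:b1} follows from $\E W_{k\wedge\nu}^2=\frac12\E(k\wedge\nu)$.

For \eqref{eq:b2} we may assume that $k$ is large. Cut the steps into three nearly equal groups. The first survives with probability $O(b'/\sqrt k)$. The partial sums of the last, read backwards, must stay below $|v|+2b'+k^\eta$, which has probability $O((|v|+b'+k^\eta)/\sqrt k)$. Given both, the sum of the middle group must lie in an interval of length $2b$. This proves the first bound.

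For the second, put $k'=\lfloor k/2\rfloor$. Given the first $k'$ steps, the probability that $|W_k-v|\le b$ is
\[
\ll bk^{-1/2}e^{-c(v-W_{k'})^2/k}\ll bk^{-1/2}(k+W_{k'}^2)v^{-2}.
\]
Now apply \eqref{eq:b1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:walk}]
(i) If $b+r\ge N^{1/9}$, the claim follows from $\bar q\gg N^{-4}$. Otherwise put $k=N-r$ and $W_i=Y_r-Y_{r+i}$. The event implies $|W_k-y|\le b$ and $W_i\ge-(2b+r)-i^\eta$ for $i\le k$. Use \eqref{eq:b2} if $\delta=0$, and the Gaussian density of $W_k$ if $\delta>0$.

(ii) By (i) we may assume that $J$ is large in terms of $b$. Put $W_i=Y_0-Y_i$. The event implies that $W_i\ge-2b-i^\eta$ for all $i$, that $|W_N-y|\le b$, and that $|W_j|\le2b+j^\eta$ for some $j\ge J$.

Suppose that $\delta>0$. The last condition has probability $O(e^{-cj})$. For $j\le N^{1/9}$, the conditional probability of the endpoint condition is then $O(\bar q)$. The larger values of $j$ contribute $o(N^{-4})$ in total.

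Suppose that $\delta=0$. For $j\le N/2$, apply \eqref{eq:b2} before and after time $j$. This gives the bound $j^{3\eta-3/2}\cdot j^\eta\bar q$, whose sum over $j\ge J$ is $O(J^{-\eta}\bar q)$. If instead $j>N/2$, then
\[
\max_{i\le N/2}(W_N-W_{N-i})=y+O(N^\eta).
\]
By comparison with Brownian motion, this has probability $O(N^{\eta-1/2})$. Survival over the first quarter of the steps costs a further $O(N^{-1/2})$. So does the endpoint condition, imposed on the second quarter. Together with \eqref{eq:b2}, this gives $O(\min\{N^{\eta-3/2},y^{-2}\})$, which is $o(\bar q(y))$ uniformly in $y$.

(iii) By (i) we may assume that $\Phi$ is supported in a fixed compact set. Let $p_k(a,y)$ be the $k$-step transition density of $W$ killed on becoming negative. By time reversal, the expectation equals
\[
\int_0^\infty\Phi(-a)p_{N-J}(a,y)\,da.
\]
Both this and $q(y)$ are $o(\bar q(y))$ if $|y-\delta N|/\sqrt N\to\infty$, or if $\delta=0$ and $y\le N^\eta$. This follows from \eqref{eq:b2} or from the Gaussian density. By passing to subsequences, we may thus assume that $y=\delta N+O(\sqrt N)$ and $y\ge N^\eta$.

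Apply the Markov property at time $M=\lfloor N^\eta\rfloor$. Let $\nu$ now be the killing time of $a+W$, and put $a'=a+W_M$. Outside an event of probability $o(N^{-10})$ we have $|a'-\delta M|\le M^{2/3}$. The free transition density from $a'$ to $y$ is then
\[
(1+o(1))(\pi N)^{-1/2}e^{-(y-\delta N)^2/N}.
\]
The Brownian bridge from $a'\ge0$ to $y$ of duration $k=N-J-M$ stays positive with probability $1-e^{-4a'y/k}$.

If $\delta>0$ this probability tends to one. So $p_{N-J}(a,y)/q(y)$ tends to $V(-a):=\pi^{-1/2}\Prob(\nu=\infty)>0$.

If $\delta=0$, the discrete bridge survives with probability $(4+o(1))(a'+O(\log N))y/N$. Since $\Prob(\nu>M)\log N\to0$, we obtain
\[
\frac{p_{N-J}(a,y)}{q(y)}\longrightarrow V(-a):=\frac4{\sqrt\pi}\lim_{M\to\infty}\E[a+W_M;\nu>M].
\]
By optional stopping, the last expectation is increasing in $M$ and at least $a$. By \eqref{eq:b1} and Cauchy--Schwarz it is $O(1+a)$. In both cases dominated convergence in $a$ completes the proof.
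\end{proof}

\end{document}
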